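# Cutoff at the entropic time on random covers of cubulated hyperbolic groups and manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** A random walk on a finite Schreier graph of a group, or Brownian motion on a finite cover of a closed manifold, cannot mix before the entropic time $h^{-1}\log V$. Here $V$ is the volume and $h$ is the entropy of the process on the group or on the universal cover. We prove that this bound is attained for every non-elementary cubulated hyperbolic group. We construct random covers on which any finitely supported, irreducible and aperiodic walk, and Brownian motion for any negatively curved metric, has cutoff at the entropic time with high probability, in total variation and in separation. For symmetric walks and for Brownian motion the profile is Gaussian. In particular, in every dimension there are closed hyperbolic manifolds on which Brownian motion mixes as fast as the volume allows. The covers are obtained by regluing a smaller cover along walls using random matchings.

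## 1 Introduction

This paper asks how fast a Markov process can mix on a finite space whose local geometry is prescribed. We treat two kinds of process together.

**Definition 1.1.** Let $\Gamma$ be a finitely generated group. A *process over $\Gamma$* is one of the following.

- **(RW)** The space $\mathbb X$ is $\Gamma$ with counting measure, and $Z_t=Z_0\xi_1\cdots\xi_t$. The steps are i.i.d. with a finitely supported law $\mu$, and the walk is irreducible and aperiodic.
- **(BM)** The group $\Gamma$ is the fundamental group of a closed Riemannian manifold $M$ of negative sectional curvature. The space $\mathbb X$ is the universal cover with its volume measure, and $Z$ is the diffusion generated by the Laplacian $\Delta$.

We write $p_t(x,y)$ for the transition density. A finite right $\Gamma$-set $\Omega$ defines a *cover* $X=(\Omega\times\mathbb X)/\Gamma$, which is a Schreier graph in case (RW) and a finite cover of $M$ in case (BM). We write $V$ for its volume and $p^X_t$ for the transition density of the projected process.

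The uniform distribution on $X$ is invariant. The total variation and separation distances are
$$d_{\rm TV}(t)=\sup_{\xi}\frac12\int_X\Big|p^X_t(\xi,\xi')-\frac1V\Big|\,d\xi',\qquad d_{\rm sep}(t)=\sup_{\xi,\xi'}\big(1-Vp^X_t(\xi,\xi')\big).$$
Both are non-increasing, and $d_{\rm TV}\le d_{\rm sep}$. A sequence of covers has *cutoff at time $t_n$* if, for every $\varepsilon\in(0,1)$, the distance tends to $1$ at time $(1-\varepsilon)t_n$ and to $0$ at time $(1+\varepsilon)t_n$. Times are rounded down in case (RW). We abbreviate "with probability tending to one" to whp.

Start $Z$ from a uniform point of a fundamental domain, and put
$$I_t=-\log p_t(Z_0,Z_t).$$
Then $I_t/t$ converges in probability to the *entropy* $h$ [Der80, KV83, Kai86], which is positive for the groups considered here. At time $t$ the process is concentrated on a set of volume about $e^{ht}$, so no cover mixes before time $(1-o(1))h^{-1}\log V$. The problem is to decide whether some sequence of covers attains this bound.

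### 1.1 Results

A group is *cubulated* if it acts properly and cocompactly on a CAT(0) cube complex. We write $\Phi$ for the standard normal distribution function.

**Theorem 1.2.** *Let $\Gamma$ be a non-elementary cubulated hyperbolic group. There are random finite $\Gamma$-sets $\Omega_n$, of deterministic size $n^{1+o(1)}$, such that the length of the shortest non-trivial element of $\Gamma$ with a fixed point in $\Omega_n$ tends to infinity. For each process over $\Gamma$, the associated covers $X_n$, of volume $V_n$, have the following properties.*

*(a) Whp $X_n$ is connected, and there is cutoff at time $h^{-1}\log V_n$ both in total variation and in separation.*

*(b) In case (BM), and in case (RW) with $\mu$ symmetric, there is $\sigma>0$ such that for every $u\in\mathbb R$ both distances at time*
$$\frac{\log V_n}{h}+u\,\frac{\sigma\sqrt{\log V_n}}{h^{3/2}}$$
*converge in probability to $\Phi(-u)$.*

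We deduce this from a sharper statement, which says that mixing on $X_n$ is governed by the law of $I_t$.

**Theorem 1.3.** *In the setting of Theorem 1.2, let $\omega_n=\lceil(\log\log n)^9\rceil$. Whp, uniformly over integers $t$ with $0.9\le ht/\log n\le1.1$,*
$$d_{\rm TV}(t)\ge\mathbb P(I_t\le\log V_n-\omega_n)-o(1),\qquad d_{\rm sep}(t+\omega_n)\le\mathbb P(I_t\le\log V_n+\omega_n)+o(1).$$

**Corollary 1.4.** *Let $M$ be a closed hyperbolic $d$-manifold which has $d\le3$ or is arithmetic of simplest type. Such manifolds exist for every $d\ge2$. Then $M$ has connected finite covers, with injectivity radius tending to infinity and volumes $V_n$, on which Brownian motion satisfies*
$$d_{\rm TV}(t_n(u))\to\Phi(-u),\qquad d_{\rm sep}(t_n(u))\to\Phi(-u),\qquad t_n(u)=\frac{\log V_n+u\sqrt{2\log V_n}}{(d-1)^2},$$
*for every $u\in\mathbb R$.*

Theorem 1.2 also applies to Gromov–Thurston manifolds [Gir17], to non-elementary finitely presented $C'(1/6)$ groups [Wis04], and to random groups of density below $1/6$ [OW11].

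**Remark 1.5.** We make no claim about normal covers, uniformly random covers, or groups that are not cubulated.

### 1.2 Relation to other works

On regular graphs the entropic bound is attained by random graphs [LS10] and by Ramanujan graphs [LP16]. Cutoff at an entropic time also holds on sparse random graphs [BLPS18], on random lifts [Con22], and on graphs with an added random matching [HSS22]. In these models the local limit is a tree or is built from pieces glued along single edges.

Bordenave and Lacoin [BL22] formulated the entropic bound for Schreier graphs of a general group. They proved that it is attained given the rapid decay property and near-optimal norm bounds, of the kind that strong convergence of permutation representations provides. Such bounds hold for free groups [BC19] and surface groups [MPvH25].

For Brownian motion, Golubev and Kamber [GK19] proved cutoff on hyperbolic surfaces that have an optimal spectral gap or satisfy a density estimate of Sarnak–Xue type [SX91]. Bordenave and Mathien [BM25] extended this spectral approach to all dimensions, again under hypotheses on the spectrum. We know of no earlier sequence of closed negatively curved manifolds of dimension $d\ge4$ that was shown to attain the entropic bound. Theorem 1.2 has no spectral hypothesis. In fact, for $d\ge4$ the manifolds of Corollary 1.4 do not have an optimal spectral gap (Remark 5.1).

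Our method comes from the work of Baran, Hermon, Šarković and Sousi [BHŠS23] on graphs with an added weighted matching. They cut a trajectory at a random time at which it crosses a matching edge, and reverse the second half. They then explore two tree-like neighbourhoods of size slightly above $\sqrt n$ and join them using concentration for the unexplored part of the matching. Their argument builds on [LS10, BS17] and on an inequality of Chatterjee [Cha07].

Other ingredients also have precedents. Free quotients obtained from disjoint hypersurfaces appear in [Lub96]. Random gluings were used to build surfaces of small diameter in [BCP21, MP26], and [CL26] finds such surfaces among the covers of any closed hyperbolic surface. Separating a subgroup by making it Zariski closed is an idea from [Ber00, LMP17].

### 1.3 Overview

We start from a cover $N$ of volume $n^{o(1)}$ that mixes quickly and contains many disjoint walls. We cut $n$ copies of $N$ along the walls, and reglue them along each wall by an independent uniform permutation. The walls take the place of the matching edges of [BHŠS23]. A trajectory in $N$ spells a word in the permutations, and this word determines the sheet in which its lift ends.

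**Words remember endpoints.** Passing from trajectories to words could lose entropy, because a letter does not say where a wall was crossed. We choose $N$ so that nearby walls carry different letters. Hyperbolicity then shows that the word of a typical trajectory determines its endpoint in $\mathbb X$.

**Reversing the second half.** We cut the word at a letter determined by the position at time $t/2$. We read one half forwards from sheet $a$ and the other backwards from sheet $b$. The cutting rule is not a stopping rule for either half, so we group words according to the lengths of their halves. Within each group the middle letter remains unexplored, and Chatterjee's inequality applies.

**All starting points.** The first letters read from the two ends involve distinct permutations. Hence the failure probability is small enough for a union bound over $a$ and $b$. We obtain a pointwise lower bound at a deterministic time, so the comparison with hitting times used in [BHŠS23] is not needed.

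### 1.4 Organisation

Section 2 constructs the covers and proves that words determine endpoints. Section 3 contains the matching estimate. Section 4 proves Theorems 1.2 and 1.3, and Section 5 treats hyperbolic manifolds. Two auxiliary lemmas are proved in the appendices.

## 2 The tree of chambers

From now on $\Gamma$ is a non-elementary hyperbolic group acting properly and cocompactly on a CAT(0) cube complex $Y$. We fix a vertex $o\in Y$ and a word metric $d(g,g')=|g^{-1}g'|$ on $\Gamma$. Positive constants $c,C$ may change from line to line. They may depend on $\Gamma$ and the process, but not on $n$, which is always large.

We use the following results.

- **(F1)** The group $\Gamma$ has a torsion-free subgroup $\Gamma'$ of finite index that is linear over $\mathbb Z$. Every quasiconvex subgroup of $\Gamma'$ is a retract of a finite-index subgroup of $\Gamma'$ [Ago13, HW08].
- **(F2)** The complex $Y$ has an essential hyperplane $\mathfrak h$, meaning that each side contains points arbitrarily far from $\mathfrak h$ [CS11].
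- **(F3)** In a non-elementary hyperbolic group, the Schreier graph of a quasiconvex subgroup of infinite index is non-amenable [Kap02].
- **(F4)** Suppose that the Zariski closure of a finitely generated subgroup of $\mathrm{GL}_\ell(\mathbb Z[1/q_0])$ has perfect identity component. Then the Cayley graphs of its reductions modulo the primes $q\nmid q_0$ form an expander family [SGV12, Theorem 1].

### 2.1 The tree

Let $H$ be the group of elements of $\Gamma'$ that preserve each side of $\mathfrak h$. It acts cocompactly on $\mathfrak h$, so it is quasiconvex. By (F1) it is a retract of a finite-index subgroup $\Gamma_0\le\Gamma'$.

**Lemma 2.1.** *There is an embedding $\varphi:\Gamma_0\to\mathrm{GL}_\ell(\mathbb Z[1/q_0])$, for some $\ell$ and $q_0$, whose Zariski closure has semisimple identity component and which has the following property. For a prime $q\nmid q_0$, let $\Gamma_0(q)$ be the kernel of $\varphi$ modulo $q$. Then*
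$$|\gamma|\ge c\log q-C\ \text{ for }\gamma\in\Gamma_0(q)\setminus\{1\},\qquad d(H,\gamma H)\ge c\log q-C\ \text{ for }\gamma\in H\Gamma_0(q)\setminus H.$$

The proof is in Appendix A.

Fix a large prime $q_1$ and put $\Gamma_1=H\Gamma_0(q_1)$. By Lemma 2.1, distinct cosets of $H$ in $\Gamma_1$ are far apart. In particular the hyperplanes $\gamma\mathfrak h$, for $\gamma H\in\Gamma_1/H$, are pairwise disjoint. Moreover, for distinct cosets $A,A'$ and all $r\ge0$,
$$\operatorname{diam}\{g:\ d(g,A)\le r,\ d(g,A')\le r\}\le2r+C.\tag{2.1}$$
To see this, let the Cayley graph be $\delta$-hyperbolic and let $H$ be $\kappa$-quasiconvex. Suppose two points of this set are more than $2r+4\delta$ apart. Since quadrilaterals are $2\delta$-slim, the midpoint of a geodesic between them lies within $\kappa+2\delta$ of both $A$ and $A'$. This is impossible when $q_1$ is large.

**Definition 2.2.** Let $T$ be the tree whose edges $e$ are the hyperplanes $\mathfrak h_e$ in the orbit $\Gamma_1\mathfrak h$, and whose vertices are the components of the complement of their union. For $g\in\Gamma$, let $\mathfrak c(g)$ be the component containing $go$.

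The group $\Gamma_1$ acts on $T$, transitively on edges, and preserves an orientation of the edges. The map $\mathfrak c$ is $\Gamma_1$-equivariant and Lipschitz.

The stabiliser $\Gamma_v$ of a vertex acts cocompactly on the closure of the corresponding component. This closure is convex and lies on one side of $\mathfrak h$. Hence $\Gamma_v$ is quasiconvex and of infinite index. So (F3) applies to $\Gamma_v$, and also to $H$.

### 2.2 The random cover

Let $S=\lceil(\log\log n)^2\rceil$. Choose a prime $q$ with $S^3\le\log q\le S^3+1$, and put
$$\Lambda=\Gamma_1\cap\Gamma_0(q).$$
This is a normal subgroup of $\Gamma_1$, of index at most $e^{CS^3}$.

The *type* of an edge of $T$ is its $\Lambda$-orbit. Number the types $1,\dots,m$, and let $f_1,\dots,f_m$ generate a free group. Crossing an edge of type $i$ spells the letter $f_i$ or $f_i^{-1}$, according to the orientation. Let $w(g,g')$ be the word spelt by the geodesic of $T$ from $\mathfrak c(g)$ to $\mathfrak c(g')$. In the free group,
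$$w(g,g')\,w(g',g'')=w(g,g''),\qquad w(\lambda g,\lambda g')=w(g,g')\quad(\lambda\in\Lambda).$$

**Definition 2.3.** Let $f_1,\dots,f_m$ act on $[n]$ on the right by independent uniform permutations. Put $\Omega_n=(\Lambda\backslash\Gamma)\times[n]$, with the action
$$(\Lambda g,a)\cdot\gamma=\big(\Lambda g\gamma,\ a\cdot w(g,g\gamma)\big).$$

This construction does not depend on the process. Now fix a process, and a bounded Borel set $F\subset\mathbb X$ that meets each $\Gamma$-orbit exactly once. In case (RW) take $F=\{1\}$. We call the sets $gF$ *tiles*. We extend $d$, $\mathfrak c$ and $w$ to $\mathbb X$ by identifying each point of $gF$ with $g$, and we regard subsets of $\Gamma$ as unions of tiles.

Put $N=\Lambda\backslash\mathbb X$ and let $|N|$ be its volume. As a measure space the cover is $X=N\times[n]$, so $V=n|N|$. Its transition density is
$$p^X_t\big((\Lambda x,a),(\Lambda y,b)\big)=\sum_{\lambda\in\Lambda}p_t(x,\lambda y)\,\mathbf 1\{a\cdot w(x,\lambda y)=b\}.\tag{2.2}$$

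### 2.3 Walls and chambers

Fix a large constant $D$. The *wall* $W_e$ is the set of $g\in\Gamma$ such that $go$ is within distance $D$ of $\mathfrak h_e$. The *chamber* $U_v$ is the set of $g$ such that $go$ is within distance $D$ of the closure of the component $v$. They have the following properties.

- **(W1)** We have $\mathfrak c^{-1}(v)\subset U_v$, and $W_e\subset U_v$ whenever $v$ is an endpoint of $e$.
- **(W2)** A ball of radius $r$ meets at most $Ce^{Cr}$ walls and chambers. Each $U_v$ is a union of boundedly many cosets $\Gamma_vg$. The wall of $\gamma\mathfrak h$ is at bounded Hausdorff distance from $\gamma H$.
- **(W3)** If $e$ is the $i$th edge of a geodesic of $T$ starting at $\mathfrak c(x)$, then $d(x,W_e)\ge ci-C$.
- **(W4)** Suppose that $e$ separates $\mathfrak c(Z_s)$ from $\mathfrak c(Z_{s'})$, where $s<s'$. Let $\tau$ be the infimum of the times after $s$ at which $\mathfrak c(Z)$ is on the other side of $e$. Then $Z_\tau\in W_e$.

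The first three follow from cocompactness and local finiteness. For (W4), the steps are bounded or the paths are continuous, so $Z_\tau$ is within bounded distance of points on both sides of $e$. It then suffices to take $D$ large.

**Lemma 2.4.** *(a) Distinct edges $e,e'$ of the same type satisfy $d(W_e,W_{e'})\ge cS^3$.*

*(b) We have $d(x,\lambda x)\ge cS^3$ for all $x\in\mathbb X$ and $\lambda\in\Lambda\setminus\{1\}$.*

*(c) We have $e^{cS^3}\le m\le e^{CS^3}$.*

*Proof.* Since $\Lambda$ is normal in $\Gamma_1$, in (a) we may assume that $e=\mathfrak h$. In (b) we may assume that $x$ lies in a fixed bounded set. Both statements then follow from Lemma 2.1 and (W2).

For a small constant $c'$, part (a) shows that distinct edges $\gamma\mathfrak h$ with $\gamma\in\Gamma_1$ and $|\gamma|\le c'S^3$ have distinct types. By (F3) there are at least $e^{cS^3}$ such edges. Finally, $m\le[\Gamma_1:\Lambda]$. ∎

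Part (b) proves the assertion about fixed points in Theorem 1.2.

### 2.4 Words determine endpoints

Let $R=C_0S$, where the constant $C_0$ is chosen in Lemma 4.2.

**Definition 2.5.** Let $e_1,\dots,e_k$ be the edges of the geodesic from $\mathfrak c(x)$ to $\mathfrak c(y)$. The pair $(x,y)$ is *linked* if there are points $x=z_0,z_1,\dots,z_{k+1}=y$ with $z_i\in W_{e_i}$ for $1\le i\le k$ and $d(z_i,z_{i+1})\le R$ for $0\le i\le k$.

This condition is symmetric and $\Gamma_1$-invariant.

**Lemma 2.6.** *Let $(x,y)$ and $(x,y')$ be linked.*

*(a) The word $w(x,y)$ is reduced.*

*(b) If $w(x,y)$ and $w(x,y')$ share their first $j$ letters, then the two geodesics of $T$ share their first $j$ edges.*

*(c) If $w(x,y)=w(x,y')$ and $y'\in\Lambda y$, then $y'=y$.*

*Proof.* Consecutive walls are within distance $R$ of each other. By Lemma 2.4(a) they have different types, which proves (a).

Use primes for the objects attached to $y'$, and suppose that the geodesics share their first $i$ edges. We claim that $d(z_i,z_i')\le3R$. For $i\le1$, both points are within $R$ of $x$. For $i\ge2$, both lie in $W_{e_i}$ and within $R$ of $W_{e_{i-1}}$, so the claim follows from (2.1) and (W2). Consequently
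$$d(z_{i+1},z'_{i+1})\le5R.$$
If the next letters agree, then Lemma 2.4(a) forces $e_{i+1}=e'_{i+1}$. This proves (b) by induction. If the words are equal, the same bound with $i=k$ gives $d(y,y')\le5R$, and (c) follows from Lemma 2.4(b). ∎

Call $(\Lambda x,\Lambda y)\in N\times N$ *generic* if no type has both a wall within distance $SR$ of $x$ and a wall within distance $SR$ of $y$.

**Lemma 2.7.** *The proportion of pairs that are not generic is $o(1)$.*

*Proof.* Let $E_i\subset N$ be the set of points within distance $SR$ of a wall of type $i$. The group $\Gamma_1/\Lambda$ preserves volume and permutes these sets transitively. By (W2), each point lies in at most $e^{CS^2}$ of them. Hence each $E_i$ has relative volume at most $e^{CS^2}/m$. The union of the sets $E_i\times E_i$ then has relative volume at most $e^{2CS^2}/m$, which is $o(1)$ by Lemma 2.4(c). ∎

### 2.5 Some preliminary bounds

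Let $G(x,y)$ be the Green function, that is, the sum or integral of $p_t(x,y)$ over $t$. The *reversed process* has density $p_t(y,x)$, and is again a process over $\Gamma$.

**Lemma 2.8.** *The following bounds hold for $Z$ and for the reversed process, uniformly in all variables.*

*(a) $\mathbb P_x\big(\sup_{s\le u}d(x,Z_s)\ge r\big)\le Ce^{Cu-cr}$.*

*(b) $\mathbb P_x(Z_s\in U_v\text{ for some }s\ge u)\le Ce^{-cu}$. Also $p_u\le Ce^{-cu}$ for $u\ge1$.*

*(c) $\mathbb P_x(Z\text{ ever visits }W_e)\le Ce^{-c\,d(x,W_e)}$.*

*(d) $\big||N|p^N_u-1\big|\le e^{-cS^4}$ for $u\ge S^4$.*

*(e) For $u\ge1$ and $\delta>0$, the set $\{z:p_u(x,z)\ge\delta\}$ meets at most $C/\delta$ tiles. Also $p_u\le CG$ for $u\ge1$.*

The proof is in Appendix B.

## 3 Matching the two halves of a word

This section is purely combinatorial. Its final step uses the following inequality.

**Lemma 3.1** ([Cha07, Proposition 1.1]). *Let $(c_{xy})$ be a square array with entries in $[0,1]$. Let $\pi$ be a uniform permutation, and put $J=\sum_xc_{x\pi(x)}$. Then, for $r>0$,*
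$$\mathbb P(|J-\mathbb EJ|\ge r)\le2\exp\Big(-\frac{r^2}{4\mathbb EJ+2r}\Big).$$

A *marked word* is a triple $(\alpha,f,\beta)$, where $f$ is a letter and $\alpha f\beta^{-1}$ is a reduced word. This word sends $a$ to $b$ exactly when $a\alpha f=b\beta$.

Let $\nu$ be a finite measure on marked words, with total mass $|\nu|$. Let $\mathcal A$ be the set of prefixes of the words $\alpha$ that occur in its support, and define $\mathcal B$ likewise for $\beta$. We regard $\mathcal A$ and $\mathcal B$ as two disjoint rooted trees, and call their elements *nodes*. The *weight* of a node of $\mathcal A$ is the mass of the marked words whose $\alpha$ begins with it. Weights in $\mathcal B$ are defined using $\beta$.

**Proposition 3.2.** *Let $m\le n$, $K=\lfloor(\log n)^2\rfloor$ and $\eta=(\log n)^{-15}$. Suppose that $|\nu|\le2$ and that the following hold.*

1. *Every marked word in the support has $S\le|\alpha|,|\beta|\le K$, and $|\mathcal A|+|\mathcal B|\le n^{2/3}$.*
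2. *The nodes of $\mathcal A\sqcup\mathcal B$ with lengths in $[1,S]$ end in letters of pairwise different types.*
3. *Every node of length $S$ has weight at most $\eta$.*
4. *Every marked word has mass at most $\eta/(m^2n)$.*

*Then, for all large $n$ and all $a,b\in[n]$,*
$$\mathbb P\Big(n\,\nu\{(\alpha,f,\beta):a\alpha f=b\beta\}<|\nu|-\frac1{\log n}\Big)\le e^{-(\log n)^2}.$$

*Proof.* Split $\nu$ into at most $K^2$ parts according to the pair $(|\alpha|,|\beta|)$. Each part satisfies the hypotheses. Put $\theta=\frac12(\log n)^{-5}$. It suffices to prove the bound for one part, with $2\theta$ in place of $1/\log n$ and with failure probability at most $e^{-(\log n)^3}$. We may therefore assume that all the words $\alpha$ and $\beta$ in the support are leaves of their trees.

**The exploration.** The *position* of a node is $a\alpha'$ for $\alpha'\in\mathcal A$, and $b\beta'$ for $\beta'\in\mathcal B$. Call a node *light* if its length is at least $S$. Each light node has weight at most $\eta$, and the weights of all light nodes sum to at most $4K$.

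The two roots are revealed at the start. We go through the other nodes in order of increasing length. To reveal a node, we query one value of a permutation, or of its inverse, at the position of its parent.

A revealed light node becomes *spoilt* as soon as it shares its position with another revealed node. A node of length greater than $S$ is skipped if its parent has been skipped or is spoilt at that moment. All other nodes are revealed.

We claim that each query asks for a value that is not yet known. For nodes of length at most $S$, this follows from hypothesis 2. For a longer node, the parent is the only revealed node at its position. The known values at that position therefore come from tree edges at the parent. None of these uses the required letter, because the words are reduced and siblings end in different letters.

Thus, given the past, each answer is uniform on a set of at least $n-Q$ points, where $Q=n^{2/3}$.

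**The lost mass.** Let $L_j$ be the total weight of the nodes that become spoilt at step $j$. These can only be the new node and at most one earlier light node, since unspoilt light nodes have distinct positions. Hence $L_j\le2\eta$.

We have $L_j=0$ unless the node of step $j$ is light. If it is light and has weight $\eta_j$, then
$$\mathbb E[L_j\mid\text{past}]\le\frac{Q\eta_j+4K}{n-Q}.$$
These deterministic bounds sum to at most $16Kn^{-1/3}$. Using $e^x\le1+2x$ on $[0,1]$ at each step, we obtain
$$\mathbb E\exp\Big(\frac1{2\eta}\sum_jL_j\Big)\le\exp\big(16Kn^{-1/3}/\eta\big)\le2.$$
It follows that
$$\mathbb P\Big(\sum_jL_j\ge\theta\Big)\le2e^{-\theta/(2\eta)}=2e^{-(\log n)^{10}/4}.\tag{3.1}$$

Call $(\alpha,f,\beta)$ *open* if, at the end, both $\alpha$ and $\beta$ are revealed and unspoilt. A marked word that is not open passes through a spoilt node. So the open words have mass at least $|\nu|-\sum_jL_j$.

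**The middle letter.** Condition on the exploration, and let $(\alpha,f,\beta)$ be open. Since $\alpha$ is an unspoilt leaf and $\alpha f$ is reduced, the image of $a\alpha$ under $f$ is unknown. Similarly, the image of $b\beta$ under $f^{-1}$ is unknown. Moreover, among open words the positions $a\alpha$ and $b\beta$ determine $\alpha$ and $\beta$.

Fix a type $i$. The unknown part of $f_i$ is a uniform bijection between two sets of some size $n_i\in[n/2,n]$. Let $c_i(x,y)$ be the mass of the open words for which $(a\alpha,f,b\beta)$ equals $(x,f_i,y)$ or $(y,f_i^{-1},x)$. By hypothesis 4,
$$c_i(x,y)\le\frac{2\eta}{m^2n}.$$
Put $J_i=\sum_xc_i(x,xf_i)$. Then $\sum_iJ_i$ is the mass of the open words with $a\alpha f=b\beta$.

The conditional mean of $J_i$ is $1/n_i$ times the mass of the open words whose middle letter has type $i$. In particular it is at most $4/n$. Divide the entries by $2\eta/(m^2n)$ and apply Lemma 3.1. This gives
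$$\mathbb P\Big(J_i\le\mathbb EJ_i-\frac{\theta}{mn}\Big)\le2\exp\Big(-\frac{\theta^2}{36\eta}\Big)=2e^{-(\log n)^5/144}.$$
Take a union bound over $i$ and combine it with (3.1). We obtain $n\sum_iJ_i\ge|\nu|-2\theta$ with the required probability. ∎

## 4 Proof of cutoff

Let $t$ be an integer with $0.9\le ht/\log n\le1.1$, and put $t_1=\lfloor t/2\rfloor$ and $t_2=t-t_1$. All error terms below are uniform in $t$.

### 4.1 Good triples

Let $x,z,y\in\mathbb X$. Let $v_0,\dots,v_k$ be the vertices of the geodesic from $\mathfrak c(x)$ to $\mathfrak c(y)$, and let $e_i$ join $v_{i-1}$ to $v_i$. Let $v_j$ be the vertex of this geodesic closest to $\mathfrak c(z)$.

**Definition 4.1.** The triple $(x,z,y)$ is *good* if the following hold.

- **(G1)** The pair $(x,y)$ is linked.
- **(G2)** We have $S+1\le j\le k-S$, and $\mathfrak c(z)$ is within distance $K$ in $T$ of both $\mathfrak c(x)$ and $\mathfrak c(y)$.
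- **(G3)** We have $p_{t_1}(x,z)\ge n^{-3/5}$ and $p_{t_2}(z,y)\ge n^{-3/5}$.
- **(G4)** We have $p_t(x,y)\le e^{-S^4}/V$.

The marked word of a good triple is $w(x,y)$, marked at its $j$th letter. It is reduced by Lemma 2.6(a).

**Lemma 4.2.** *Let $\Lambda Z_0$ be uniform on $N$. If $C_0$ is large enough, then*
$$\mathbb P\big((Z_0,Z_{t_1},Z_t)\text{ is good}\big)\ge\mathbb P(I_t\ge\log V+S^4)-o(1).$$

*Proof.* Consider two events concerning the trajectory on $[0,t]$:

1. $d(Z_s,Z_{s'})\le R$ whenever $|s-s'|\le S$;
2. no chamber is visited at two times that differ by $S$ or more.

Apply Lemma 2.8(a) at each integer time. For large $C_0$, it shows that the first event fails with probability at most $Cte^{-S}$.

For the second event, fix an integer $i$ and a small constant $\varepsilon>0$. The process moves more than $\varepsilon S$ from $Z_i$ during $[i,i+1]$ with probability at most $Ce^{-c\varepsilon S}$. At most $Ce^{C\varepsilon S}$ chambers meet the ball of radius $\varepsilon S$ around $Z_i$. By Lemma 2.8(b), each is visited at some time from $i+S$ onwards with probability at most $Ce^{-cS}$. So the second event fails with probability at most $Cte^{-cS}=o(1)$.

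Suppose that both events hold, and take $(x,z,y)=(Z_0,Z_{t_1},Z_t)$. Let $\tau_i$ be the infimum of the times at which $\mathfrak c(Z)$ is beyond $e_i$, and put $\tau_0=0$ and $\tau_{k+1}=t$. These times are non-decreasing.

By (W4), $Z_{\tau_i}\in W_{e_i}$ for $1\le i\le k$. By (W1), both $Z_{\tau_i}$ and $Z_{\tau_{i+1}}$ lie in $U_{v_i}$ for $0\le i\le k$. Hence $\tau_{i+1}-\tau_i<S$, and the points $Z_{\tau_i}$ show that (G1) holds.

The vertex $v_j$ lies on the geodesic from $\mathfrak c(x)$ to $\mathfrak c(z)$, and on the one from $\mathfrak c(z)$ to $\mathfrak c(y)$. By (W1) and (W4), the chamber $U_{v_j}$ is therefore visited both in $[0,t_1]$ and in $[t_1,t]$. It is also visited at time $\tau_j$, so $|\tau_j-t_1|<S$. It follows that
$$j\ge t_1/S-1,\qquad k-j\ge t_2/S-2,$$
and both quantities are much larger than $S$. The first event also gives $d(x,z),d(z,y)\le Ct$. Since $\mathfrak c$ is Lipschitz, (G2) holds.

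Both $Z_0$ and $Z_{t_1}$ are uniform modulo $\Gamma$. So the negative logarithms of the densities in (G3) have the laws of $I_{t_1}$ and $I_{t_2}$. Since $ht_1,ht_2\le0.56\log n$, condition (G3) holds whp. Finally, (G4) is the event $I_t\ge\log V+S^4$. ∎

### 4.2 Upper bounding the mixing time

For $x,y\in\mathbb X$, give each good triple $(x,z,\lambda y)$, with $z\in\mathbb X$ and $\lambda\in\Lambda$, the weight
$$|N|\,p_{t_1}(x,z)\,p_{t_2}(z,\lambda y)\,dz.$$
Let $\nu_{x,y}$ be the resulting measure on marked words. It is deterministic and depends only on $\Lambda x$ and $\Lambda y$. By (2.2),
$$Vp^X_t\big((\Lambda x,a),(\Lambda y,b)\big)\ge n\,\nu_{x,y}\{a\alpha f=b\beta\}.\tag{4.1}$$
The average of $|\nu_{x,y}|$ over $N\times N$ is the probability estimated in Lemma 4.2.

**Lemma 4.3.** *If $(\Lambda x,\Lambda y)$ is generic, then $\nu_{x,y}$ satisfies the hypotheses of Proposition 3.2.*

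*Proof.* By Lemma 2.4(c) we have $m\le n$. By Lemma 2.8(d) we have $|\nu_{x,y}|\le|N|p^N_t(\Lambda x,\Lambda y)\le2$.

For a good triple $(x,z,\lambda y)$, the word $\alpha$ is spelt by an initial segment of the geodesic from $\mathfrak c(x)$ to $\mathfrak c(z)$. After translating by $\lambda^{-1}$, the word $\beta$ is spelt by an initial segment of the geodesic from $\mathfrak c(y)$ to $\mathfrak c(\lambda^{-1}z)$.

*Hypothesis 1.* The bounds on the lengths follow from (G2). By (G3) and Lemma 2.8(e), each of $z$ and $\lambda^{-1}z$ ranges over at most $Cn^{3/5}$ tiles. Hence $|\mathcal A|+|\mathcal B|\le CKn^{3/5}\le n^{2/3}$.

*Hypothesis 2.* By Lemma 2.6(b), each non-root node of $\mathcal A$ determines an edge of $T$, namely the last edge of its segment. Distinct nodes give distinct edges, because an edge determines the geodesic leading to it from $\mathfrak c(x)$. If the node has length at most $S$, then (G1) puts its wall within distance $SR$ of $x$. Since $2SR$ is much smaller than $S^3$, these edges have distinct types by Lemma 2.4(a).

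The same argument applies to $\mathcal B$, starting from $y$. By genericity, no type occurs in both families.

*Hypothesis 3.* Take a node of $\mathcal A$ of length $S$, with edge $e$. In each triple that contributes to its weight, $\mathfrak c(z)$ lies beyond $e$. Summing over $\lambda$ and using Lemma 2.8(d), we find that the weight is at most
$$2\,\mathbb P_x\big(\mathfrak c(Z_{t_1})\text{ lies beyond }e\big)\le2\,\mathbb P_x(Z\text{ visits }W_e)\le Ce^{-cS}\le\eta.$$
Here we used (W4), Lemma 2.8(c) and (W3).

For a node of $\mathcal B$ with edge $e$, substitute $z'=\lambda^{-1}z$. The weight is at most
$$\int_{\mathfrak c(z')\text{ beyond }e}\Big(|N|\sum_{\lambda}p_{t_1}(\lambda^{-1}x,z')\Big)\,p_{t_2}(z',y)\,dz'.$$
The factor in brackets is at most $2$. The same estimate then applies to the reversed process started from $y$.

*Hypothesis 4.* By Lemma 2.6(c), the word determines $\lambda$. By (G4), its mass is therefore at most $|N|p_t(x,\lambda y)\le e^{-S^4}/n$. This is at most $\eta/(m^2n)$ by Lemma 2.4(c). ∎

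**Proposition 4.4.** *Whp, for every $t$ in the stated range,*
$$d_{\rm sep}(t+2S^4)\le\mathbb P(I_t<\log V+S^4)+o(1).$$

*Proof.* For $x,y\in N$, put
$$\psi_t(x,y)=\min_{a,b}Vp^X_t\big((x,a),(y,b)\big).$$
Fix a generic pair. By (4.1), Proposition 3.2 and a union bound over $a$ and $b$,
$$\psi_t(x,y)\ge|\nu_{x,y}|-1/\log n$$
except with probability $n^2e^{-(\log n)^2}$.

Now apply Fubini's theorem, Markov's inequality, and a union bound over the $O(\log n)$ values of $t$. Whp, for every $t$, the generic pairs at which this inequality fails have relative volume at most $1/n$. Since $|\nu_{x,y}|\le2$, Lemmas 2.7 and 4.2 give
$$\frac1{|N|^2}\iint\psi_t(x,y)\,dx\,dy\ge\mathbb P(I_t\ge\log V+S^4)-o(1).$$

Let $s=S^4$, and let $\xi,\xi'\in X$ project to $\bar\xi,\bar\xi'\in N$. Summing $p^X_s$ over a fibre, in either variable, gives $p^N_s$. The Chapman–Kolmogorov equation and Lemma 2.8(d) therefore yield
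$$Vp^X_{t+2s}(\xi,\xi')\ge\iint p^N_s(\bar\xi,x)\,\psi_t(x,y)\,p^N_s(y,\bar\xi')\,dx\,dy\ge\frac{1-o(1)}{|N|^2}\iint\psi_t(x,y)\,dx\,dy.$$
This holds for all $\xi$ and $\xi'$, which proves the proposition. ∎

### 4.3 Lower bounding the mixing time

The following standard bound holds for every cover.

**Lemma 4.5.** *For all $t,\omega>0$, we have $d_{\rm TV}(t)\ge\mathbb P(I_t\le\log V-\omega)-e^{-\omega}$.*

*Proof.* Fix $x$. The set $\{y:p_t(x,y)\ge e^\omega/V\}$ has volume at most $Ve^{-\omega}$, so its projection to $X$ has uniform measure at most $e^{-\omega}$. The process started from $x$ lies in this set at time $t$ with probability $\mathbb P_x(I_t\le\log V-\omega)$. Now average over $x\in F$. ∎

### 4.4 Proof of Theorems 1.2 and 1.3

*Proof of Theorem 1.3.* Combine Lemma 4.5 and Proposition 4.4, using $2S^4\le\omega_n$ and the monotonicity of $d_{\rm sep}$. ∎

*Proof of Theorem 1.2.* We have $|\Omega_n|=n[\Gamma:\Lambda]=n^{1+o(1)}$, and $h>0$ by Lemma 2.8(b). Part (a) follows from Theorem 1.3, the convergence $I_t/t\to h$, and $d_{\rm TV}\le d_{\rm sep}$. The cover is connected as soon as $d_{\rm sep}(t)<1$ for some $t$.

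For part (b) we use the central limit theorem for the Green function. It states that there is $\sigma>0$ with
$$\frac{-\log G(Z_0,Z_t)-ht}{\sigma\sqrt t}\Longrightarrow\mathcal N(0,1).\tag{4.2}$$
In case (BM) this is due to Ledrappier [Led95]. For symmetric finitely supported walks it is due to Björklund [Bjö10]; see also [BQ16].

We transfer (4.2) to $I_t$. By Lemma 2.8(e), $I_t\ge-\log G(Z_0,Z_t)-C$. For the other direction, let $B$ be the ball of radius $C_1t$ around $x$. By Lemma 2.8(a), we have $Z_t\in B$ whp if $C_1$ is large.

The ball $B$ has volume at most $e^{Ct}$, so Lemma 2.8(b) gives $\mathbb P_x(Z_s\in B)\le\min(1,Ce^{Ct-cs})$. Hence $\int_BG(x,y)\,dy\le Ct$, and
$$\mathbb P_x\big(Z_t\in B,\ p_t(x,Z_t)\le t^{-3}G(x,Z_t)\big)\le t^{-3}\int_BG(x,y)\,dy\le Ct^{-2}.$$
Thus $I_t=-\log G(Z_0,Z_t)+O(\log t)$ whp, and (4.2) also holds for $I_t$.

Let $t$ differ by $O(\omega_n)$ from the time in part (b). Since $\omega_n=o(\sqrt{\log V_n})$, we obtain $\mathbb P(I_t\le\log V_n\pm\omega_n)\to\Phi(-u)$. Theorem 1.3 and monotonicity complete the proof. ∎

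## 5 Hyperbolic manifolds

*Proof of Corollary 1.4.* The fundamental groups in question are cubulated by [BW12], which uses [KM12] in dimension three. In $\mathbb H^d$, the function $-\log G$ equals $d-1$ times the Riemannian distance, up to a bounded error away from the diagonal. The distance travelled by Brownian motion is asymptotically normal, with mean $(d-1)t$ and variance $2t$. Hence $h=(d-1)^2$ and $\sigma^2=2(d-1)^2$.

Apply Theorem 1.2(b) for rational $u$, and choose realisations by a diagonal argument. Monotonicity extends the conclusion to all real $u$. The injectivity radius tends to infinity by Lemma 2.4(b). ∎

**Remark 5.1.** For $d\ge4$, these manifolds satisfy
$$\lambda_1(X_n)\le d-2+o(1),\qquad\text{while}\qquad d-2<(d-1)^2/4.$$
Indeed, the limit set of $H$ separates the sphere at infinity, so its dimension $\delta$ is at least $d-2$. By [Sul87], the bottom of the spectrum of $H\backslash\mathbb H^d$ is $\delta(d-1-\delta)\le d-2$. By Lemma 2.1, any compact subset of $H\backslash\mathbb H^d$ embeds in $H\Lambda\backslash\mathbb H^d$ for large $n$. The latter manifold has diverging volume and is covered by $X_n$. A compactly supported test function now gives the bound.

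## Appendix A: Proof of Lemma 2.1

Let $\rho:\Gamma_0\to H$ be a retraction, and let $\iota$ be a faithful integral representation of $\Gamma_0$. Put $\varphi_0(\gamma)=(\iota(\gamma),\iota(\rho\gamma))$.

Let $\mathbf G$ be the Zariski closure of $\varphi_0(\Gamma_0)$, and let $\mathbf R$ be its solvable radical. The quotient $\mathbf G/\mathbf R$ is a linear algebraic group over $\mathbb Q$ with semisimple identity component. Let $\varphi$ be the induced homomorphism to it. Since $\Gamma_0$ is finitely generated, $\varphi$ takes values in some $\mathrm{GL}_\ell(\mathbb Z[1/q_0])$.

In a torsion-free hyperbolic group, every non-trivial solvable subgroup is infinite cyclic and has infinite cyclic normaliser. The kernel of $\varphi$ is solvable and normal in the non-elementary group $\Gamma_0$, so it is trivial.

**The subgroup $H$ is Zariski closed.** Let $\mathbf L$ be the Zariski closure of $\varphi_0(H)$. It lies in the diagonal. The preimage under $\varphi$ of the Zariski closure of $\varphi(H)$ is
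$$\widehat H=\varphi_0^{-1}(\mathbf R\mathbf L).$$
Since $H\le\widehat H$, we have $\widehat H=A\rtimes H$, where $A=\widehat H\cap\ker\rho$.

If $\gamma\in A$, then $(\iota(\gamma),1)=(r_1g,r_2g)$ for some $(r_1,r_2)\in\mathbf R$ and $(g,g)\in\mathbf L$. Hence $\iota(\gamma)=r_1r_2^{-1}$. Both projections of $\mathbf R$ are solvable subgroups of the Zariski closure of $\iota(\Gamma_0)$, and the first is normal in it. Their product is therefore solvable, and so is $A$.

Suppose that $A$ is non-trivial. Then $\widehat H$, which normalises $A$, is infinite cyclic. So $H\cong\widehat H/A$ is finite, and hence trivial. But then $\widehat H=\ker\varphi$ is trivial, a contradiction. Thus $\widehat H=H$.

It follows that there are finitely many integer polynomials $P_i$ in the matrix entries such that $\gamma\in H$ if and only if $P_i(\varphi(\gamma))=0$ for all $i$.

**The two estimates.** For a fixed integer polynomial $P$, the rational number $P(\varphi(\gamma))$ has numerator at most $e^{C(|\gamma|+1)}$ in absolute value. If it is non-zero and vanishes modulo $q$, then $|\gamma|\ge c\log q-C$. Applying this to the entries of $\varphi(\gamma)-I$ gives the first estimate.

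Now let $\gamma\in H\Gamma_0(q)\setminus H$. Choose $\gamma'\in H\gamma H$ with $|\gamma'|=d(H,\gamma H)$. Then $\varphi(\gamma')$ is congruent modulo $q$ to an element of $\varphi(H)$, so every $P_i(\varphi(\gamma'))$ vanishes modulo $q$. At least one of these numbers is non-zero, because $\gamma'\notin H$. This gives the second estimate. ∎

## Appendix B: Proof of Lemma 2.8

**(a)** In case (RW) the steps are bounded. In case (BM), let $r$ be the Riemannian distance from $x$. Laplacian comparison gives $\Delta\cosh r\le C\cosh r$, so $e^{-Cs}\cosh r(Z_s)$ is a supermartingale. Apply the maximal inequality, and use the fact that $d$ is quasi-isometric to the Riemannian distance.

**(b) and (d).** The Schreier graphs $\Gamma_v\backslash\Gamma$ are non-amenable by (F3), and there are at most two orbits of vertices $v$. The Cayley graphs of $\Gamma_1/\Lambda$ are expanders by (F4) and Lemma 2.1. Since $\Gamma_1$ has finite index, so are the Schreier graphs $\Lambda\backslash\Gamma$.

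It follows that the transition operator at time $u$ has norm at most $Ce^{-cu}$ on $L^2(\Gamma_v\backslash\mathbb X)$, and on the mean-zero functions in $L^2(N)$. In case (RW), use Cheeger's inequality and the fact that some convolution power of $\mu$ dominates a positive multiple of the step law of lazy simple random walk. In case (BM), use the comparison between a Riemannian cover and its Schreier graph [Bro85, Bro86].

In case (BM), the heat kernel of any cover at time $1$ is bounded by that of $M$. So in both cases, for $u\ge1$, the transition density on $\Gamma_v\backslash\mathbb X$ is at most $Ce^{-cu}$, and
$$\big|p^N_u-1/|N|\big|\le Ce^{-cu}.$$
Since $|N|\le e^{CS^3}$, this proves (d). It also proves the bound on $p_u$ in (b).

By (W2), any fixed neighbourhood of $U_v$ has bounded volume modulo $\Gamma_v$. So $Z_i$ lies in such a neighbourhood with probability at most $Ce^{-ci}$. In case (BM), conditionally on a visit to $U_v$ during $[i-1,i]$, the process lies in a fixed neighbourhood of $U_v$ at time $i$ with probability at least $c$. Summing over integers $i\ge u$ proves (b).

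**(c)** Let $r=d(x,W_e)$, and put $u=\varepsilon r$ for a small constant $\varepsilon$. Use (a) for visits before time $u$. For later visits, use (b) and the inclusion $W_e\subset U_v$.

**(e)** Both claims are immediate in case (RW). In case (BM), the parabolic Harnack inequality [LY86] gives
$$p_u(x,z)\le Cp_{u+s}(x,z')$$
for $u\ge1$, $s\in[1,2]$, and $z,z'$ in the same tile. So each tile that meets the given set has probability at least $c\delta$ at time $u+1$. Integrating over $s$ with $z'=z$ gives $p_u\le CG$. ∎
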